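\documentclass[12pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\newenvironment{pf}{\par{\bf Proof. }}{\ {\bf Q.E.D.}\par}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\CO}{\mathcal O}
\newcommand{\CA}{\mathcal A}
\newcommand{\CH}{\mathcal H}
\newcommand{\CT}{\mathcal T}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\Sg}{\mathfrak S_g}
\newcommand{\ee}{\mathbf e}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\Td}{\mathrm{Td}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ac}{\widehat{c}_1}
\newcommand{\aCH}{\widehat{\mathrm{CH}}}
\newcommand{\Disc}{\mathrm{Disc}}
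\newcommand{\tr}{\operatorname{tr}}

\title{The Kronecker limit formula for theta divisors\\ and their discriminant over $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute exactly the analytic torsion of every smooth ample divisor in a complex abelian variety, by means of the determinant of an explicit complex of theta series. We find the extreme Fourier coefficients of this determinant and show that, for principal polarisations, it is the discriminant of the theta divisor in every characteristic. This extends the arithmetic formula of Maillot and R\"ossler to singular fibres and to all polarisations, and gives it with integer coefficients in the principal case.
\end{abstract}

\section{Introduction}

Our purpose is to make exact and integral the relation between the analytic torsion of theta divisors and Siegel modular forms.

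Let $\Theta$ be a smooth theta divisor in a principally polarised abelian variety of dimension $g\geqslant2$. Yoshikawa \cite{Y} proved that its analytic torsion is given by the Petersson norm of a cusp form of weight $k_g:=(g+3)\,g!/2$ which vanishes on the Andreotti--Mayer locus. He proved an analogous statement for other ample divisors. His theorem identifies the form up to a constant factor, and he asked for its field of definition. Maillot and R\"ossler \cite[Th.~2.4]{MR} expressed the torsion through the Hodge bundle in the group $\aCH^1(B)_\Q$, for a family of theta divisors which is smooth over the whole of an arithmetic variety $B$. They deduced that a power of the form, of undetermined exponent, is proportional to a modular form for $\Gamma(1,2)$ defined over $\Q$. The case $g=2$ goes back to \cite{BMM} and \cite{U}. For $g\geqslant5$ it is pointed out in \cite{GIMS} that no explicit equation is known for the second component of the Andreotti--Mayer divisor.

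We prove three results. They concern a function $\Delta$, attached to an ample divisor of any type, which we define as the determinant of an explicit finite complex. For theta divisors we write it $\Delta_g$.

The first is a limit formula with no undetermined constant, for every smooth ample divisor and every flat metric (Theorem \ref{th:torsion}). For a theta divisor with the metric of the polarisation it reads
\begin{equation}\label{eq:main}
(-1)^{g+1}\,T(\Theta)=\frac{1}{(g+1)!}\log\Big(\det(4\pi\operatorname{Im}\tau)^{k_g}\,|\Delta_g(\tau)|^2\Big)+\kappa_g+\kappa_g' .
\end{equation}
Here $\CH_l:=1+\frac12+\dots+\frac1l$ and
\begin{align*}
\kappa_g&:=\frac1{g+1}\sum_{l=1}^{g-1}\CH_l+2\sum_{\substack{0<m<g\\ m\ \mathrm{odd}}}\binom gm\big(\zeta'(-m)+\CH_m\zeta(-m)\big),\\
\kappa'_g&:=\sum_{j=2}^g(-1)^j\binom gj\log j .
\end{align*}

The second describes the Fourier expansion of $\Delta$ (Theorems \ref{th:fourier} and \ref{th:siegel}). The coefficients are coprime integers. The vertices of the Newton polyhedron of $\Delta_g$ correspond bijectively to the Delaunay triangulations of $\Z^g$. The coefficient at a vertex is $\pm\prod_\sigma V_\sigma^{V_\sigma}$, where the $V_\sigma$ are the normalised volumes of the simplices. In particular $\Delta_g$ is normalised by the condition that one explicit coefficient be equal to $1$.

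The third is arithmetic. We remove from \cite[Th.~2.4]{MR} the hypothesis that the polarisation is principal, and we require smoothness of the generic fibre only (Theorem \ref{th:general}). In the principal case we show that $\Delta_g$ is the discriminant of the theta divisor over $\Z$, characteristic $2$ included, and we obtain the formula in $\aCH^1(B)$ itself (Theorem \ref{th:integral}). A formula for the Faltings height follows. For the other polarisations we obtain the arithmetic identity with rational coefficients only.

Several of the ideas are borrowed. The computation of $\kappa_g$ on the target of the Gauss map is that of \cite{MR}. The Bismut--Lebeau theorem and Bost's formula for the torsion of abelian varieties already appear in \cite{Y}. Determinants of Koszul complexes go back to Cayley, and Section 4 is a periodic analogue of the theorem of Gelfand, Kapranov and Zelevinsky on the principal $A$-determinant \cite[Ch.~10]{GKZ}.

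Our terminology and normalisations in Arakelov theory are those of \cite{GS1} and \cite{GS2}. For determinants of complexes and their divisors we refer to \cite{KM} and \cite[App.~A]{GKZ}.

\section{The discriminant of a theta function}

Let $g\geqslant2$, let $M\subset\Z^g$ be a subgroup of finite index $d$, and let $\tau$ be a point of the Siegel half space $\Sg$. We write $\ee(x):=\exp(2\pi ix)$ and $\tau[m]:={}^tm\tau m$. Put $A:=\CC^g/(\Z^g+\tau M)$. Let $L$ be the line bundle on $A$ whose sections are the $\Z^g$-periodic functions satisfying $f(z+\tau\mu)=\ee(-\frac12\tau[\mu]-\mu\cdot z)f(z)$ for $\mu\in M$. For $N\geqslant1$ the $dN^g$ series
$$
\theta_{N,b}(z):=\sum_{m\in b+NM}\ee\Big(\frac{\tau[m]}{2N}+m\cdot z\Big),\qquad b\in\Z^g/NM,
$$
form a basis of $H^0(A,L^N)$. We denote their exterior product by $\xi_N$. For a non-zero vector $c=(c_b)_{b\in\Z^g/M}$ we put $f:=\sum_bc_b\theta_{1,b}$ and $D:=\operatorname{div}f$. Up to isomorphism and translation, every ample effective divisor in a complex abelian variety arises in this way.

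Let $C^0\to\dots\to C^s$ be an exact complex of vector spaces, with generators $b_j\in\det C^j$. The line $\bigotimes_j(\det C^j)^{(-1)^{s-j}}$ has a canonical element $\one$. The {\it determinant} of the complex is the ratio of $\one$ to $\bigotimes_jb_j^{(-1)^{s-j}}$; for $s=1$ it is the usual determinant. We consider it up to sign. It is an alternating product of minors of the differentials, and it is multiplicative in short exact sequences of complexes. It is homogeneous of degree $\sum_j(-1)^{s-j}j\dim C^j$ in the differential.

Let $W:=\Z\oplus\Z^g$, with basis $e_0,\dots,e_g$. For $v\in\Z^g$ put $\tilde v:=(1,v)\in W$. For $\mu\in M$ let $u_\mu$ be the automorphism $(r,x)\mapsto(r,x+r\mu)$ of $W$. Fix an integer $n\geqslant1$. For $0\leqslant j\leqslant g+1$ and $N=n+j$, we define
$$
C^j:=\{w:\Z^g\to\Lambda^jW\ ;\ w(m+N\mu)=u_\mu w(m)\text{ for all }m\in\Z^g,\ \mu\in M\}.
$$
This is a free $\Z$-module of rank $\binom{g+1}jdN^g$. We define $\partial:C^j_\CC\to C^{j+1}_\CC$ by
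\begin{equation}\label{eq:diff}
(\partial w)(m):=\sum_{v\in\Z^g}c_v\,\ee\Big(\frac{\tau[m-(N+1)v]}{2N(N+1)}\Big)\ \tilde v\wedge w(m-v).
\end{equation}
Identify $V:=\CC e_1\oplus\dots\oplus\CC e_g$ with $H^0(A,\Omega^1_A)$ by $e_k=2\pi i\,\dd z_k$, and identify $w$ with the series $\sum_mw(m)\,\ee(\tau[m]/2N+m\cdot z)$. Then $\partial$ is exterior multiplication by $fe_0+\dd f$, so that $\partial^2=0$. We put
$$
\Delta(c,\tau):=\det(C^\bullet_\CC,\partial),
$$
the determinant being taken with respect to $\Z$-bases of the $C^j$. We shall see at the end of Section 3 that it does not depend on $n$.

The restriction of $\dd f$ to $D$ is a section of $V\otimes L|_D$, which vanishes exactly at the singular points of $D$. Let $K^\bullet$ be its Koszul complex, with terms
$$
K^j:=\Lambda^jV\otimes L^{n+1+j}|_D\qquad(0\leqslant j\leqslant g).
$$
For $N\geqslant2$ the sheaf $L^N|_D$ has no higher cohomology, and $H^0(D,L^N)$ is the quotient of $H^0(A,L^N)$ by $fH^0(A,L^{N-1})$. Its determinant is thus generated by $\eta_N:=\xi_N\otimes\xi_{N-1}^{-1}$. Together with the basis $(e_J)$ of $\Lambda^jV$, this gives a generator of $\det H^0(D,K^j)$.

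\begin{lemma}\label{lem:compare}
There is a surjection of complexes $C_\CC^{\bullet+1}\to H^0(D,K^\bullet)$ with exact kernel. If $D$ is smooth, both complexes are exact and have the same determinant.
\end{lemma}
\begin{pf}
Write the series of $w\in C^j_\CC$ as $e_0\wedge\alpha+\beta$, where $\alpha$ and $\beta$ take values in $\Lambda^\bullet V$. Since $u_\mu$ acts trivially on $\Z^g$ and on $W/\Z^g$, the map $w\mapsto\alpha$ gives an exact sequence
$$
0\to E^j\to C^j_\CC\to\Lambda^{j-1}V\otimes H^0(A,L^{n+j})\to0,\qquad E^j:=\Lambda^jV\otimes H^0(A,L^{n+j}).
$$
It comes from an exact sequence of lattices, in which the outer terms have the bases $e_J\otimes\theta_{n+j,b}$. We have
$$
\partial(e_0\wedge\alpha+\beta)=e_0\wedge(f\beta-\dd f\wedge\alpha)+\dd f\wedge\beta .
$$
Hence $w\mapsto(-1)^j\alpha|_D$ is a surjection of complexes. In degree $j$ its kernel is an extension of $E^{j-1}$ by $E^j$, the projection being $w\mapsto\alpha/f$. For $\beta\in E^j$ the projection of $\partial\beta$ is $\beta$. The kernel is therefore exact, of determinant $\pm1$. If $D$ is smooth, then $K^\bullet$ is an exact complex of sheaves without higher cohomology, and $H^0(D,K^\bullet)$ is exact.
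\end{pf}

The next lemma is a form of the classical theory of resultants.

\begin{lemma}\label{lem:dvr}
Let $X$ be a flat projective scheme over a discrete valuation ring $R$, with fibres of pure dimension $r$. Let $s=(s_0,\dots,s_r)$ be sections of an ample line bundle $L$ with no common zero on the generic fibre. Place the last term of their Koszul complex $L^n\to\dots\to L^{n+r+1}$ in degree $0$, and let $\delta_n(s)$ be the alternating sum of the lengths of its hypercohomology modules. Then $\delta(s):=\delta_n(s)$ is independent of $n$ and non-negative. It vanishes if and only if the $s_i$ have no common zero on $X$.
\end{lemma}
\begin{pf}
Choose $N$ such that $L^N$ is very ample. Let $B'$ be the affine space over $R$ of $(r+1)$-tuples of sections of $L^N$, and let $p:X\times B'\to B'$ be the projection. The zero scheme $\Sigma$ of the universal tuple is a vector subbundle of corank $r+1$ of $X\times B'\to X$. The universal Koszul complex, twisted by any power of $L$, is thus a resolution of a line bundle on $\Sigma$.

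On the generic fibre of $X$, $r+1$ general hyperplanes through a point meet in a finite set. So each component of $\Sigma$ maps generically finitely onto a divisor of $B'$. The Knudsen--Mumford divisor of the direct image of the universal complex is therefore $p_*[\Sigma]$, whatever the twist. It is effective, with support $p(\Sigma)$. Its formation commutes with base change along the section $s^N=(s_0^N,\dots,s_r^N)$ of $B'$. The three assertions therefore hold for the numbers $\delta_n(s^N)$, formed with the Koszul complex of $s^N$ which begins with $L^n$.

In the derived category, the two-term complex of a product of two sections is an extension of the two-term complexes of the factors. Hence
$$
\delta_n(s^N)=\sum_{0\leqslant j_0,\dots,j_r<N}\delta_{n+j_0+\dots+j_r}(s).
$$
Now $\delta_n(s)$ is a polynomial in $n$, being an alternating sum of Hilbert polynomials. As the left side is constant, this polynomial is constant and equals $N^{-r-1}\delta_n(s^N)$.
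\end{pf}

\begin{prop}\label{prop:holo}
The function $\Delta$ is a homogeneous polynomial of degree $d\,(g+1)!$ in $c$, with coefficients holomorphic on $\Sg$. For $c\ne0$ it vanishes if and only if $D$ is singular. Along an analytic arc on which $c\neq0$ and $D$ is generically smooth, its order is $\delta(\dd f|_D)$.
\end{prop}
\begin{pf}
If all the $c_b$ equal $1$, then $D$ is an \'etale cover of a theta divisor, which is smooth for general $\tau$ \cite{AM}. So $\Delta$ is a non-zero meromorphic function. An arc as in the statement gives a projective family over $\CC[[t]]$, to which the proof of Lemma \ref{lem:compare} applies. The valuation of the determinant of a generically exact complex of free modules is the alternating sum of the lengths of its cohomology. The order of $\Delta$ is thus $\delta(\dd f|_D)$.

By Lemma \ref{lem:dvr}, $\Delta$ has no poles for $c\neq0$ and has the stated zeros. Its degree in $c$ is
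$$\sum_j(-1)^{g+1-j}j\binom{g+1}jd(n+j)^g=d\,(g+1)!.$$
Being homogeneous of positive degree and holomorphic for $c\ne0$, it is a polynomial in $c$.
\end{pf}

\section{The analytic torsion of an ample divisor}

On a compact K\"ahler manifold $X$ of dimension $r$ we use the form
$$\underline\omega=\frac i{2\pi}\sum_{j,k}\langle\partial/\partial z_j,\partial/\partial z_k\rangle\,\dd z_j\wedge\dd\bar z_k$$
and the volume form $\underline\omega^r/r!$. For a hermitian holomorphic bundle $\overline F$, let $\zeta_q$ be the zeta function of $\bar\partial\bar\partial^*+\bar\partial^*\bar\partial$ on $F$-valued $(0,q)$-forms. We put
$$T(X,\overline F):=\sum_q(-1)^{q+1}q\,\zeta_q'(0),\qquad T(X):=T(X,\overline\CO).$$
For a generator $s$ of $\lambda_X(F):=\bigotimes_q(\det H^q(X,F))^{(-1)^q}$ we write
$$
\nu(s):=-\log\|s\|^2_{L^2}-T(X,\overline F).
$$
Thus $\exp(-\nu(s))$ is the square of the Quillen norm of $s$.

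We keep the notation of Section 2 and suppose $D$ smooth. We give $A$ any flat K\"ahler metric, and $D$ and its normal bundle the induced metrics. Let $h$ be any smooth metric on $L$. Let $h'$ be a second one, chosen so that $\dd f$ is an isometry from the normal bundle onto $L|_D$.

Let $\overline{\mathcal E}:0\to E\to V^\vee\otimes\CO\to Q\to0$ be the universal sequence on $\PP^{g-1}$, with its induced metrics, and put $x:=c_1(\overline Q)$. The Gauss map $\gamma:D\to\PP^{g-1}$ pulls $\overline{\mathcal E}$ back to the normal sequence of $D$. In particular $\gamma^*\overline Q=(L,h')|_D$, and $\gamma$ has degree $\int_Dc_1(L)^{g-1}=d\,g!$.

For every $N\in\Z$ we have $\lambda_D(L^N)=\lambda_A(L^N)\otimes\lambda_A(L^{N-1})^{-1}$. On the left side we form $\nu$ with the metric $h'$. The Quillen metrics on the right side, formed with $h$, define a second function $\nu^A$. The difference $\epsilon(N):=\nu-\nu^A$ is a real number.

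\begin{lemma}\label{lem:BL}
There are a real number $I$ and a polynomial $p$ of degree $<g$ such that
$$
\epsilon(N)=\big(N^{g+1}-(N-1)^{g+1}\big)\,I+p(N)
$$
for all $N$. Moreover
$$p(0)=(-1)^g\,2d\sum_{\substack{0<m<g\\ m\ \mathrm{odd}}}\binom gm\big(\zeta'(-m)+\CH_m\zeta(-m)\big).$$
\end{lemma}
\begin{pf}
The Todd form of $A$ is $1$. By the anomaly formula \cite{BGS1}, replacing $h$ by $h'$ changes $\nu$ on $\lambda_A(L^N)$ by the integral of the Bott--Chern form $\widetilde{\ch}(L^N,h^N,h'^N)$. This integral is a constant times $N^{g+1}$. We may therefore suppose that $h=h'$.

We apply the Bismut--Lebeau theorem \cite[Th.~0.1]{BL} to the resolution $L^{N-1}\to L^N$ of $L^N|_D$. Its singular current is computed in \cite[Th.~3.17]{BGS2}; compare \cite[Th.~2.4]{Y}. As $TA$ is flat, the theorem states that
\begin{multline*}
\epsilon(N)=\int_A\ch(\overline L^N)\,\Td^{-1}(\overline L)\log\|f\|^2\\
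+\int_D\ch(\overline L^N)\Big(\Td^{-1}(\overline L)\,\gamma^*\widetilde{\Td}(\overline{\mathcal E})-\Td(TD)R(TD)\Big).
\end{multline*}
Here $\Td^{-1}(x)=(1-e^{-x})/x$, and $R$ is the additive genus of the series
$$R(x)=\sum_{m\ \mathrm{odd}}\big(2\zeta'(-m)+\CH_m\zeta(-m)\big)\frac{x^m}{m!}.$$
Bott--Chern classes carry the sign of \cite{GS1}, which is opposite to that of \cite{BL}: the image of $\widetilde{\Td}(\overline{\mathcal E})$ in the arithmetic Chow ring is $\widehat{\Td}(\overline E)\widehat{\Td}(\overline Q)-1$.

The coefficient of $x^g$ in $e^{Nx}\Td^{-1}(x)$ is $(N^{g+1}-(N-1)^{g+1})/(g+1)!$. The first integral thus has the required form. By \cite[II, Prop.~5.3]{GS1}, as worked out in the proof of \cite[Lemme 2.3]{MR}, we have
$$
\widetilde{\Td}(\overline{\mathcal E})=\sum_{m\ \mathrm{odd}}\CH_m\zeta(-m)\frac{x^m}{m!}.
$$
In cohomology $\Td(E)=\Td^{-1}(x)$ and $R(E)=-R(x)$. The second integral is therefore
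$$
p(N)=2d\,g!\int_{\PP^{g-1}}e^{Nx}\,\frac{1-e^{-x}}x\sum_{m\ \mathrm{odd}}\big(\zeta'(-m)+\CH_m\zeta(-m)\big)\frac{x^m}{m!}.
$$
This is a polynomial of degree $<g$, and expanding it at $N=0$ gives the stated value.
\end{pf}

Put $\chi_N:=\chi(D,L^N)=d(N^g-(N-1)^g)$. For $N=n+1+j$ there is an isometry
\begin{equation}\label{eq:Kj}
\lambda_D(K^j)=\lambda_D(L^N)^{\binom gj}\otimes(\det V)^{\binom{g-1}{j-1}\chi_N}.
\end{equation}
We use it to extend $\nu^A$ to the line $\lambda(K):=\bigotimes_j\lambda_D(K^j)^{(-1)^{g-j}}$. This line contains the canonical element $\one$. The following identities between finite differences, in which $N=n+1+j$, will serve several times:
\begin{equation}\label{eq:differences}
\begin{gathered}
\sum_j(-1)^{g-j}\binom gj\big(N^{g+1}-(N-1)^{g+1}\big)=(g+1)!,\\
\sum_j(-1)^{g-j}\binom gj\chi_N=0,\qquad\sum_j(-1)^{g-j}\binom{g-1}{j-1}\chi_N=d\,g!.
\end{gathered}
\end{equation}

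\begin{prop}\label{prop:key}
We have $\displaystyle(-1)^g\epsilon(0)=-\frac{\nu^A(\one)}{(g+1)!}+d\,\kappa_g$.
\end{prop}
\begin{pf}
Lemma \ref{lem:BL} and \eqref{eq:differences} give $\nu(\one)-\nu^A(\one)=(g+1)!\,I$. By the anomaly formula for an acyclic complex \cite[Th.~0.3]{BGS1},
$$\nu(\one)=\int_D\Td(\overline{TD})\,\widetilde{\ch}(\overline K).$$
The hermitian complex $\overline K$ is the pull-back by $\gamma$ of the Koszul complex $\overline K_0$ with terms $\Lambda^jV\otimes Q^{n+1+j}$. An orthonormal basis of $V$ gives a model of $\overline K_0$ on $\PP^{g-1}_\Z$. Put $\hat x:=\ac(\overline Q)$. The image of $\widetilde{\ch}(\overline K_0)$ in the arithmetic Chow ring of $\PP^{g-1}_\Z$ is
$$
\sum_j(-1)^{g-j}\,\widehat{\ch}(\overline K{}_0^j)=e^{(n+1)\hat x}(e^{\hat x}-1)^g=\hat x^g .
$$
We multiply by $\widehat{\Td}(\overline E)$ and take arithmetic degrees. The degree of $\hat x^g$ is $\frac12\sum_{l<g}\CH_l$ \cite[II, 5.4]{GS1}, and the degree of the class of a form is half its integral. Hence $\nu(\one)=d\,g!\sum_{l<g}\CH_l$. This determines $I$, and it remains to substitute in $\epsilon(0)=(-1)^gI+p(0)$.
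\end{pf}

We now write $Y:=\operatorname{Im}\tau$ and take for $h$ the metric
$$\|f\|^2=|f(z)|^2\exp(-2\pi Y^{-1}[\operatorname{Im}z]).$$
Then $c_1(L,h)=\frac i2\sum(Y^{-1})_{jk}\dd z_j\wedge\dd\bar z_k$. Let $\rho_1,\dots,\rho_g$ be the eigenvalues of $c_1(L,h)$ with respect to $\underline\omega$, and let $\rho$ be their product. The volume of $A$ is $d/\rho$. The square of the pointwise norm of $\Omega:=e_1\wedge\dots\wedge e_g$ is
$$
G:=\rho\det(4\pi Y).
$$
We normalise Serre duality in dimension $r$ by the trace $(2\pi i)^{-r}\int$. It is then an isometry for the $L^2$ metrics. Let $\xi_{-1}\in\lambda_A(L^{-1})$ be given by the basis of $H^g(A,L^{-1})$ dual to the $\theta_{1,b}\,\Omega$.

\begin{lemma}\label{lem:theta}
For $N\geqslant1$ and for $N=-1$ we have $\nu(\xi_N)=\frac12dN^g\log G$. Moreover
$$\nu^A(\one)=-\log|\Delta(c,\tau)|^2-d\,g!\log G.$$
\end{lemma}
\begin{pf}
Let $N\geqslant1$. Integration over $\operatorname{Re}z$ shows that the $\theta_{N,b}$ are orthogonal. Unfolding the remaining integral gives
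$$
\|\theta_{N,b}\|_{L^2}^2=\frac1{\rho\det Y}\int_{\R^g}e^{-2\pi NY^{-1}[y]}\,\dd y=\rho^{-1}\det(2NY)^{-1/2}.
$$
Bost's formula \cite[Prop.~4.2]{Bo} states that
$$T(A,\overline L^N)=\tfrac12dN^g\log\big(\rho\,(N/2\pi)^g\big).$$
These two formulas give $\nu(\xi_N)$. By duality $T(A,\overline L^{-1})=(-1)^{g+1}T(A,\overline L)$; see \cite[Prop.~2.1]{Y}. Since $\|\theta_{1,b}\Omega\|_{L^2}^2=((2\pi)^g\det(4\pi Y))^{1/2}$, we obtain $\nu(\xi_{-1})$.

By \eqref{eq:Kj}, the value of $\nu^A$ on the generator of $\lambda_D(K^j)$ chosen in Section 2 is $\big(\frac12\binom gj-\binom{g-1}{j-1}\big)\chi_N\log G$. The last assertion now follows from \eqref{eq:differences} and Lemma \ref{lem:compare}.
\end{pf}

Choose $b_0$ with $c_{b_0}\ne0$, and let $\varphi_b$ be the Poincar\'e residue of $\theta_{1,b}\,\Omega/f$ on $D$. We put
$$
\Pi:=|c_{b_0}|^{-2}\det\Big(\frac{i^{(g-1)^2}}{(2\pi)^{g-1}}\int_D\varphi_b\wedge\overline{\varphi_{b'}}\Big)_{b,b'\ne b_0}.
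$$
The next proof shows that $\Pi$ does not depend on $b_0$. For $d=1$ and $c=1$ we have $\Pi=1$. For $J\subset\{1,\dots,g\}$ we write $\rho_J:=\sum_{j\in J}\rho_j$.

\begin{lemma}\label{lem:L2}
We have
$$
(-1)^g\epsilon(0)=(-1)^{g+1}T(D)-\sum_{J\ne\emptyset}(-1)^{|J|}\log\rho_J-\log\big(d\,\Pi\det(4\pi Y)\big)+\frac d2\log G .
$$
\end{lemma}
\begin{pf}
Let $\xi_0\in\lambda_A(\CO)$ be given by orthonormal bases of the $H^q(A,\CO)$ for $q<g$, and by the dual of $\Omega$ for $q=g$. For the trivial bundle on $A$ we have $\zeta_q=\binom gq\zeta_0$, so that $T(A)=0$ because $g\geqslant2$. The element $\eta_0:=\xi_0\otimes\xi_{-1}^{-1}$ thus satisfies
$$
\nu^A(\eta_0)=(-1)^g\Big(\log\big(d\det(4\pi Y)\big)-\frac d2\log G\Big).
$$
The restriction $H^q(A,\CO)\to H^q(D,\CO)$ is bijective for $q<g-1$ and injective for $q=g-1$. In the last case the dual of the cokernel is the image of the residue map on $H^0(A,\Omega_A^g\otimes L)$, whose kernel is $\CC f\Omega$. The generator of the determinant of this dual which corresponds to $\eta_0$ is $\pm c_{b_0}^{-1}\bigwedge_{b\ne b_0}\varphi_b$. The square of its norm is $\Pi$.

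Take orthonormal linear coordinates $z'_j$ on $A$ which diagonalise $c_1(L,h)$. The forms $\dd\bar z'_J$ remain harmonic on $D$. On a manifold of dimension $r$, the $L^2$ product of two $(0,q)$-forms is $\int\alpha\wedge\bar\beta\wedge\underline\omega^{r-q}/(r-q)!$, times a constant which depends only on $q$. Since the class of $D$ is $c_1(L,h)$, the $\dd\bar z'_J$ remain orthogonal on $D$, and their squared norms are multiplied by $\sum_{j\notin J}\rho_j$. Passing to complements of subsets, we find
$$
\nu(\eta_0)=-T(D)-(-1)^g\sum_{J\ne\emptyset}(-1)^{|J|}\log\rho_J-(-1)^g\log\Pi .
$$
The lemma follows by subtraction.
\end{pf}

Proposition \ref{prop:key} and Lemmas \ref{lem:theta} and \ref{lem:L2} together give the limit formula.

\begin{theor}\label{th:torsion}
For every smooth ample divisor $D$ and every flat K\"ahler metric on $A$,
\begin{align*}
(-1)^{g+1}T(D)={}&\frac{\log|\Delta(c,\tau)|^2}{(g+1)!}-\frac{d(g-1)}{2(g+1)}\log\big(\rho\det(4\pi Y)\big)+\log\big(d\,\Pi\det(4\pi Y)\big)\\
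&+d\,\kappa_g+\sum_{J\ne\emptyset}(-1)^{|J|}\log\rho_J .
\end{align*}
\end{theor}

For $d=1$, $c=1$ and $\underline\omega=c_1(L,h)$ this is formula \eqref{eq:main}. The existence of a holomorphic function satisfying a formula of this shape is due to Yoshikawa \cite[Th.~5.1, 5.2]{Y}. The theorem identifies that function, including its constant factor.

The theorem shows that $|\Delta|$ is independent of $n$. The determinants for two values of $n$ thus differ by a constant of modulus one. They are real when $c$ is real and $\tau$ is purely imaginary. Hence {\it $\Delta$ is independent of $n$, up to sign}.

\section{The Fourier coefficients of the discriminant}

Let $\CQ$ be the real vector space of functions on $\Z^g$ of the form $\psi(v)=\frac12Y[v]+\psi'(v)$, with $Y$ real symmetric and $\psi'$ real and $M$-periodic. Let $\CQ^+$ be the cone where $Y$ is positive definite. An element $\beta=\frac12\tau[\cdot]+\beta'$ of $\CQ+i\CQ^+$ determines a pair $(c,\tau)$, with $c_v=\ee(\beta'(v))$. By \eqref{eq:diff}, $\Delta$ is invariant under a lattice of translations in $\CQ$. It thus has an expansion
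$$
\Delta=\sum_\ell a(\ell)\,\ee(\ell(\beta)),
$$
indexed by a lattice of rational linear forms $\ell$ on $\CQ$. Each $\ee(\ell(\beta))$ that occurs is a monomial in $c$ times an exponential $\ee(\tr S\tau)$.

For $\psi\in\CQ^+$, let $\hat\psi$ be the largest convex function on $\R^g$ which is at most $\psi$ on $\Z^g$. Its domains of linearity form an $M$-periodic decomposition of $\R^g$ into lattice polytopes. For $d=1$ this is the Delaunay decomposition of $Y$; for the general case see \cite{Al}. We call $\psi$ {\it generic} if each maximal cell contains exactly $g+1$ lattice points at which $\hat\psi=\psi$. The decomposition is then a triangulation $\CT$. For a simplex $\sigma$ of $\CT$ with vertices $v_0,\dots,v_g$ we put $V_\sigma:=|\det(\tilde v_0,\dots,\tilde v_g)|$. Unless stated otherwise, sums and products over $\sigma$ run over the $g$-dimensional simplices modulo $M$.

The basic example is Voronoi's principal cone. Put $x_0:=0$, choose $y_{ij}>0$, and let
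\begin{equation}\label{eq:principal}
Y[x]=\sum_{0\leqslant i<j\leqslant g}y_{ij}(x_i-x_j)^2,\qquad\psi'=0 .
\end{equation}
Then $\hat\psi$ is obtained by replacing each square by its piecewise linear interpolation at the integers. The cells are the translates of the $g!$ simplices $1\geqslant x_{s(1)}\geqslant\dots\geqslant x_{s(g)}\geqslant0$, where $s$ is a permutation. So $\psi$ is generic. We call its triangulation $\CT_0$. All its volumes $V_\sigma$ equal $1$.

Let $\psi$ be generic, with triangulation $\CT$. We define a map $\partial_\infty:C^j\to C^{j+1}$ by
$$
(\partial_\infty w)(m):=\sum_v\tilde v\wedge w(m-v).
$$
The sum is over the vertices $v$ of $\CT$ such that $v$ and $(m-v)/(n+j)$ lie in a common simplex. We shall see below that $\partial_\infty$ is a limit of differentials, so that $\partial_\infty^2=0$.

\begin{lemma}\label{lem:limit}
Let $n\geqslant g+1$. The complex $(C^\bullet_\Q,\partial_\infty)$ is exact, with determinant $\pm\prod_\sigma V_\sigma^{V_\sigma}$. If $\CT=\CT_0$, then $(C^\bullet,\partial_\infty)$ is exact over $\Z$.
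\end{lemma}
\begin{pf}
Let $\sigma$ be a simplex of any dimension $r$, with vertices $v_0,\dots,v_r$ and relative interior $\sigma^\circ$. Let $C^j_\sigma\subset C^j$ consist of the functions supported where $m/(n+j)\in\sigma^\circ+M$. Then $C^j$ is the direct sum of the $C_\sigma^j$, over the simplices of all dimensions modulo $M$. The map $\partial_\infty$ sends $C^j_\sigma$ into the sum of $C^{j+1}_\sigma$ and of terms attached to simplices of larger dimension. It suffices to treat the graded pieces $C^\bullet_\sigma$ of the resulting filtration.

The set of points $(N,m)\in W$ with $N>0$ and $m/N\in\sigma^\circ$ is the disjoint union of the sets $q+\sum_i\Z_{\geqslant0}\tilde v_i$, where $q$ runs over $W\cap\sum_i(0,1]\,\tilde v_i$. The first coordinate $q_0$ of $q$ is at most $g+1$. If $r=g$ there are $V_\sigma$ such points $q$. Hence $C_\sigma^\bullet$ is the direct sum over $q$ of the complexes with terms
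$$
\Lambda^jW\otimes\Z[X_0,\dots,X_r]_{b+j},\qquad b=n-q_0\geqslant0,
$$
and differential $\sum_iX_i\,\tilde v_i\wedge$. The subscript denotes the degree of the polynomials.

Replace the $\tilde v_i$ by the columns of an arbitrary $(g+1)\times(r+1)$ matrix $U$. Over a field in which $U$ has rank $r+1$, the complex is exact. Indeed it is then a homogeneous part of the tensor product of the Koszul complex of $X_0,\dots,X_r$ with an exterior algebra. The cohomology of this tensor product lies in polynomial degree $0$ and positive exterior degree, whereas $b+j>0$ for $j>0$.

The determinant is thus a rational function of $U$ which is a unit on the locus of maximal rank in $\operatorname{Spec}\Z[U]$. If $r<g$, the complement of this locus has codimension at least $2$, and the determinant is $\pm1$. If $r=g$, it is $\pm(\det U)^e$ for some integer $e$. Its degree is
$$\sum_j(-1)^{g+1-j}j\binom{g+1}j\binom{b+j+g}g=g+1,$$
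so $e=1$. This proves the first assertion. For $\CT_0$, all the matrices $U$ have maximal rank modulo every prime. The complex is then exact modulo every prime, and so over $\Z$.
\end{pf}

\begin{theor}\label{th:fourier}
{\rm(i)} Let $\psi$ be generic. Among the $\ell$ with $a(\ell)\ne0$, exactly one minimises $\ell(\psi)$. The corresponding term of $\Delta$ is
$$
\pm\prod_{\sigma=[v_0,\dots,v_g]}\bigg(V_\sigma\;c_{v_0}\cdots c_{v_g}\;\ee\Big(\frac1{2(g+2)}\sum_{i<j}\tau[v_i-v_j]\Big)\bigg)^{V_\sigma}.
$$
{\rm(ii)} The coefficients $a(\ell)$ are integers, and one of them is $\pm1$.
\end{theor}
\begin{pf}
(i) Let $n\geqslant g+1$. Let $\beta_\CT$ be the function on $\R^g$ which is affine on each simplex and agrees with $\beta$ at the vertices. The function $\phi(x):=\beta_\CT(x)-\frac12\tau[x]$ is $M$-periodic. In $C^j_\CC$, with $N=n+j$, make the substitution $w(m)=\ee(N\phi(m/N))\,w'(m)$. The differential becomes
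$$
(\partial'w')(m)=\sum_v\ee(\ell_{m,v}(\beta))\ \tilde v\wedge w'(m-v),
$$
where
$$
\ell_{m,v}(\beta)=\beta(v)+N\beta_\CT\Big(\frac{m-v}N\Big)-(N+1)\beta_\CT\Big(\frac m{N+1}\Big).
$$
These are rational linear forms with bounded denominators. We obtain
$$\Delta=\ee(\ell_n(\beta))\det(C_\CC^\bullet,\partial'),$$
with
$$
\ell_n(\beta)=\sum_j(-1)^{g+1-j}\binom{g+1}jF(n+j),\qquad F(N):=\sum_{m\in\Z^g/NM}N\phi(m/N).
$$
We have $\psi_\CT=\hat\psi$. By convexity $\ell_{m,v}(\psi)\geqslant0$. Equality holds if and only if $v$ is a vertex lying in a common simplex with $(m-v)/N$, and in that case $\ell_{m,v}$ vanishes identically. For fixed $m$, the number $\ell_{m,v}(\psi)$ grows quadratically in $v$. Put $\beta=\alpha+it\psi$ and let $t\to+\infty$. By dominated convergence $\partial'\to\partial_\infty$, uniformly in $\alpha\in\CQ$. Lemma \ref{lem:limit} now gives
$$
\sum_\ell a(\ell)\,\ee\big((\ell-\ell_n)(\alpha)\big)\,e^{-2\pi t(\ell-\ell_n)(\psi)}\longrightarrow\pm\prod_\sigma V_\sigma^{V_\sigma},
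$$
uniformly in $\alpha$. Taking Fourier coefficients in $\alpha$, we see that $a(\ell_n)=\pm\prod V_\sigma^{V_\sigma}$. We also see that $\ell(\psi)>\ell_n(\psi)$ for every other $\ell$ with $a(\ell)\neq0$.

This property characterises $\ell_n$, which is therefore independent of $n$. So the $(g+1)$-th difference of $F$ is constant for large $N$. It follows that $F$ is eventually a polynomial of degree at most $g+1$, and that
$$
\ell_n(\beta)=(g+1)!\lim_{N\to\infty}\frac{F(N)}{N^{g+1}}=(g+1)!\int_{\R^g/M}\phi(x)\,\dd x .
$$
In barycentric coordinates $t_0,\dots,t_g$ on $\sigma$ we have
$$\phi=\sum_it_i\,\beta'(v_i)+\tfrac12\sum_{i<j}t_it_j\,\tau[v_i-v_j].$$
Since $\int_\sigma t_i=V_\sigma/(g+1)!$ and $\int_\sigma t_it_j=V_\sigma/(g+2)!$ for $i\neq j$, we get the stated term.

(ii) Take $\psi$ as in \eqref{eq:principal}. By (i), one coefficient is $\pm1$. By Lemma \ref{lem:limit} there are decompositions $C^j=B^j\oplus B^{j+1}$ over $\Z$ such that $\partial_\infty$ kills $B^j$ and maps $B^{j+1}\subset C^j$ identically onto $B^{j+1}\subset C^{j+1}$. Then $\det(C_\CC^\bullet,\partial')$ is the alternating product of the determinants of the blocks $B^{j+1}\to B^{j+1}$ of $\partial'$.

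Each of these determinants has the form $1+\sum b(\ell)\ee(\ell(\beta))$, with $b(\ell)\in\Z$ and $\ell(\psi)>0$. For $t$ large, $\sum|b(\ell)|e^{-2\pi t\ell(\psi)}<1$. The series with integer coefficients form a closed subring of the Banach algebra of absolutely convergent Fourier series on $\CQ+it\psi$. By the geometric series, this subring contains the inverses of our determinants. It therefore contains $\Delta$.
\end{pf}

\section{The modular forms of Yoshikawa}

We now take $M=\Z^g$ and put $\Delta_g(\tau):=\Delta(1,\tau)=\sum_Sa(S)\,\ee(\tr S\tau)$. The divisor $D$ is the theta divisor $\Theta$, and we use the metric with $\underline\omega=c_1(L,h)$. We call $S$ an {\it exponent} if $a(S)\ne0$. We call it a {\it vertex} if, for some positive definite $Y$, it is the only exponent which minimises $\tr SY$. For a Delaunay triangulation $\CT$ we put
$$
S_\CT:=\frac1{2(g+2)}\sum_{\sigma=[v_0,\dots,v_g]}V_\sigma\sum_{i<j}(v_i-v_j)\,{}^t(v_i-v_j).
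$$
Let us compute $S_0:=S_{\CT_0}$. The edges of $\CT_0$ are the indicator vectors of the non-empty subsets of $\{1,\dots,g\}$. A subset with $r$ elements occurs in $r!\,(g-r+1)!$ of the $g!$ simplices. Now
$$
\sum_r\binom{g-1}{r-1}r!\,(g-r+1)!=\frac{(g+2)!}6,\qquad\sum_r\binom{g-2}{r-2}r!\,(g-r+1)!=\frac{(g+2)!}{12}.
$$
So the diagonal entries of $S_0$ equal $(g+1)!/12$, and its other entries equal $(g+1)!/24$. We fix the sign of $\Delta_g$ by the condition $a(S_0)=1$.

\begin{theor}\label{th:siegel}
The function $\Delta_g$ is a cusp form of weight $k_g$ for $\mathrm{Sp}_{2g}(\Z)$, with a character of order at most $2$ if $g=2$. It has integer Fourier coefficients and satisfies \eqref{eq:main}. The map $\CT\mapsto S_\CT$ is a bijection from the Delaunay triangulations of $\Z^g$ onto the vertices, and $a(S_\CT)=\pm\prod_\sigma V_\sigma^{V_\sigma}$.
\end{theor}
\begin{pf}
Formula \eqref{eq:main}, the integrality and the value of $a(S_\CT)$ have been proved. An isomorphism of principally polarised abelian varieties is an isometry which carries a theta divisor to a translate of a theta divisor. By \eqref{eq:main}, the function $(\det\operatorname{Im}\tau)^{k_g}|\Delta_g|^2$ is thus invariant under $\mathrm{Sp}_{2g}(\Z)$. Hence $\Delta_g$ is modular of weight $k_g$ with a character. The abelianisation of $\mathrm{Sp}_{2g}(\Z)$ has order $2$ for $g=2$ and is trivial for $g\geqslant3$.

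For every exponent $S$ and every $Y$ as in \eqref{eq:principal}, we have $\tr SY\geqslant\tr S_0Y$. Letting all the $y_{ij}$ other than $y_{01}$ tend to $0$, we get $S_{11}\geqslant(g+1)!/12$. The set of exponents is stable under $\mathrm{GL}_g(\Z)$. So all the exponents are positive definite, and $\Delta_g$ is a cusp form.

Each $S_\CT$ is a vertex by Theorem \ref{th:fourier}. Conversely, the exponents are positive definite and lie in a lattice, so the set of $Y$ which select a given vertex is open. This set contains a generic $Y$, since by Voronoi's theory these are dense. Finally, let $\psi=\frac12Y[\cdot]$ be generic with triangulation $\CT$, and let $\CT'\ne\CT$ be another Delaunay triangulation. By convexity $\psi_{\CT'}\geqslant\psi_\CT$, and the two functions are not equal. Therefore
$$\tr S_{\CT'}Y-\tr S_\CT Y=(g+1)!\int_{\R^g/\Z^g}(\psi_{\CT'}-\psi_\CT)>0,$$
and $S_{\CT'}\neq S_\CT$.
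\end{pf}

In other words, on the positive definite cone the normal fan of the Newton polyhedron of $\Delta_g$ is the second Voronoi decomposition. The diagonal entry $(g+1)!/12$ of $S_0$ is the order of vanishing at the boundary found by Mumford \cite{Mu2}.

Let $\chi_g$ be the product of the even theta constants. The power of $2$ below also occurs in Ichikawa's work on $\chi_g$ \cite{Ic}.

\begin{cor}\label{cor:J}
We have $\Delta_g=\pm2^{-2^{g-1}(2^g-1)}\chi_g\,J_g^2$, where $J_g$ is a modular form with coprime integer coefficients. Moreover $J_2=J_3=1$, and $J_4$ is a multiple of the Schottky form.
\end{cor}
\begin{pf}
By Theorem \ref{th:torsion}, $\Delta_g$ and the form of the Main Theorem of \cite{Y} have proportional absolute values. They are thus proportional. By \cite[(1.6)]{Y}, which rests on \cite{De}, $\Delta_g/\chi_g$ is the square of a modular form. That form is constant for $g=2,3$ and is a multiple of the Schottky form for $g=4$.

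Order the exponents by $\tr SY$, where $Y$ is as in \eqref{eq:principal} and the $y_{ij}$ are linearly independent over $\Q$. The $2^g$ even theta constants whose first characteristic is zero have integer coefficients and first coefficient $1$. Each of the other $2^{g-1}(2^g-1)$ is $\pm2$ times a series with these properties. For a suitable sign, $J_g^2$ thus has integer coefficients and first coefficient $1$. So we may take $J_g$ with rational coefficients and first coefficient $1$. The denominators of a modular form with rational coefficients are bounded \cite[Ch.~V, \S1]{FC}, and Gauss's lemma concludes the proof.
\end{pf}

{\bf Remark.} The form $\Delta_g$ vanishes to order one along the divisor of $\chi_g$ in $\Sg$ \cite[Prop.~4.1, Th.~5.2]{Y}. Hence, for an integer $l\geqslant1$, the function $\exp((-1)^{g+1}lT(\Theta))$ is the squared Petersson norm of a modular form only if $(g+1)!$ divides $l$. By \eqref{eq:main} the value $l=(g+1)!$ is attained, with a character when $g=2$. This settles the exponent left undetermined in \cite{MR}.

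{\bf Remark.} The constant $\kappa_g+\kappa_g'$ equals $4\zeta'(-1)+\log2$ for $g=2$, and $6\zeta'(-1)+\frac18+\log\frac83$ for $g=3$.

\section{The arithmetic formula with singular fibres}

Let $B$ be a regular integral scheme, flat and quasi-projective over an arithmetic ring. Let $\pi:\CA\to B$ be an abelian scheme of relative dimension $g\geqslant2$. Let $D\subset\CA$ be an effective Cartier divisor which is flat over $B$ and relatively ample, and let $d$ be the Euler characteristic of $L:=\CO(D)$ on the fibres. We suppose only that the fibre of $D$ over the generic point of $B$ is smooth. We choose a smooth conjugation-invariant metric on $V:=\pi_*\Omega^1_{\CA/B}$. It defines flat metrics on the complex fibres and a metric on $\omega:=\det V$.

The complex $K^\bullet$ of Section 2 is defined on $D$. Let $\Disc$ be the Knudsen--Mumford divisor of its direct image on $B$. Thus $\lambda(K)=\CO(\Disc)$, with canonical section $\one$. The multiplicity of $\Disc$ at a point $b$ of codimension one is the number $\delta$ of Lemma \ref{lem:dvr} over $\CO_{B,b}$. It is non-negative, and it is zero exactly when $D_b$ is smooth. If $D_b$ has isolated singularities, the derivatives $\partial_jf$ of a local equation form a regular sequence on $D$ over $\CO_{B,b}$. The multiplicity is then the length over $\CO_{B,b}$ of the scheme $f=\partial_1f=\dots=\partial_gf=0$.

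Let $\lambda_D(\CO)$ be the determinant of the cohomology of $\CO_D$, and put
$$
\mathcal M:=\lambda_D(\CO)^{(-1)^g(g+1)!}\otimes\CO(-\Disc).
$$
Over the points of $B(\CC)$ with smooth fibre, we metrise $\mathcal M$ by the Quillen metric and the condition $\|\one\|=1$.

\begin{theor}\label{th:general}
This metric extends smoothly to $B(\CC)$, and in $\aCH^1(B)_\Q$ we have
$$
\ac(\overline{\mathcal M})=\frac{d\,(g-1)\,g!}2\ \ac(\overline\omega)+\big[\,0,\ d\,(g+1)!\,\kappa_g\,\big].
$$
\end{theor}
\begin{pf}
Choose a smooth conjugation-invariant metric $h$ on $L$. Since $\pi$ is smooth, the functions $\nu^A$ define smooth metrics on $\lambda_D(\CO)$ and on $\lambda(K)$ over all of $B(\CC)$, and hence on $\mathcal M$. By Proposition \ref{prop:key}, the metric of the statement is given by $\nu^A+d\,(g+1)!\,\kappa_g$. It remains to compute the classes of the metrics $\nu^A$.

The relative tangent bundle of $\pi$ is $\pi^*\overline V^\vee$. The arithmetic Riemann--Roch theorem \cite[Th.~7]{GS2} for $\pi$ thus gives, for all $N\in\Z$,
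$$
\ac(\lambda_\CA(\overline L^N))=N^{g+1}\alpha-\tfrac12dN^g\,\ac(\overline\omega),\qquad\alpha:=\frac{\pi_*(\ac(\overline L)^{g+1})}{(g+1)!}.
$$
For the metrics $\nu^A$, the class of $\lambda_D(\CO)$ is therefore $(-1)^g(\alpha+\frac d2\ac(\overline\omega))$. By \eqref{eq:Kj} and \eqref{eq:differences}, the class of $\lambda(K)$ is $(g+1)!\,\alpha+d\,g!\,\ac(\overline\omega)$. In $\mathcal M$ the terms in $\alpha$ cancel, and the formula follows.
\end{pf}

We return to principal polarisations, and write $\Theta$ for $D$. Let $\mathsf A_g$ be the moduli stack of principally polarised abelian schemes over $\Z$. We use two results of Faltings and Chai.

First, $\mathsf A_g$ is smooth over $\Z$, with geometrically irreducible fibres \cite[Ch.~IV, 5.10]{FC}. Second, let $\Phi$ be a Siegel modular form of weight $k$ with integer Fourier coefficients. Then $\Phi\,\Omega^k$ is a section of $\omega^k$ on $\mathsf A_g$, and it extends to the toroidal compactifications over $\Z$. It vanishes on $\mathsf A_g\otimes\mathbb F_p$ only if $p$ divides all the coefficients. It vanishes on the boundary if $\Phi$ is a cusp form \cite[Ch.~V, \S1]{FC}.

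The proof of the next lemma is the usual argument for the smoothness of a hypersurface with a unimodular Newton subdivision.

\begin{lemma}\label{lem:charp}
For every prime $p$, the generic principally polarised abelian variety in characteristic $p$ has a smooth theta divisor.
\end{lemma}
\begin{pf}
By irreducibility, one example suffices. Let $k$ be a complete algebraically closed non-archimedean field of characteristic $p$, and let $t\in k$ with $0<|t|<1$. Let $Y$ be as in \eqref{eq:principal}, with all $y_{ij}=1$. The quotient of $(k^*)^g$ by the periods $t^{2Y\mu}$, $\mu\in\Z^g$, is a principally polarised abelian variety. Its theta divisor is defined by $\theta(u)=\sum_mt^{Y[m]}u^m$; see \cite{Mu1} or \cite[Ch.~6]{FvdP}. We have
$$
\Big(\theta,\ u_1\frac{\partial\theta}{\partial u_1},\dots,u_g\frac{\partial\theta}{\partial u_g}\Big)=\sum_m t^{Y[m]}u^m\ \tilde m .
$$
For any $u$, the indices $m$ which maximise $|t^{Y[m]}u^m|$ are the vertices of a simplex of $\CT_0$. The corresponding vectors $\tilde m$ are linearly independent modulo $p$. The sum is therefore non-zero.
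\end{pf}

We give the complex fibres the metric of the polarisation. Then $\|\Omega\|^2=\det(4\pi Y)$, so that the metric of $\omega$ is $\|\alpha\|^2=(2\pi)^{-g}|\int\alpha\wedge\bar\alpha|$. In the next theorem, when $g=2$, one must replace $\Delta_2$ by its square and multiply both equalities by $2$.

\begin{theor}\label{th:integral}
The form $\Delta_g$ is a section of $\omega^{k_g}$ on $\mathsf A_g$. It is non-zero at a geometric point, of any characteristic, if and only if the theta divisor is smooth. On $B$ we have $\operatorname{div}\Delta_g=\Disc$, and the equality
$$
\frac{(g+3)\,g!}2\ \ac(\overline\omega)=\Big[\,\Disc,\ (g+1)!\,\big((-1)^gT(\Theta)+\kappa_g+\kappa'_g\big)\Big]
$$
holds in $\aCH^1(B)$.
\end{theor}
\begin{pf}
By Theorem \ref{th:siegel}, $\Delta_g$ is a section over $\Z$. It vanishes identically on no fibre $\mathsf A_g\otimes\mathbb F_p$, since $a(S_0)=1$. Let $U\to\mathsf A_g$ be an \'etale covering by a scheme, on which the polarisation is given by a relative theta divisor. The scheme $U$ is regular. The divisors $\operatorname{div}\Delta_g$ and $\Disc$ on $U$ agree over $\CC$, by Proposition \ref{prop:holo}. The first has no vertical component. By Lemma \ref{lem:charp}, neither has the second. So they are equal.

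Every point of $U$ is either a generic point or the centre of a discrete valuation of the function field of its component. Lemma \ref{lem:dvr} and base change thus give the criterion for smoothness.

Let $b\in B$ have codimension one. Over the strict henselisation of $\CO_{B,b}$, the classifying map lifts to $U$, and $\Theta$ is a translate of the pull-back of the divisor on $U$. Translation does not change $\delta$. By base change, $\operatorname{div}\Delta_g=\Disc$ on $B$. Finally
$$k_g\,\ac(\overline\omega)=\big[\operatorname{div}\Delta_g,\,-\log\|\Delta_g\|^2\big],$$
and \eqref{eq:main} gives the stated equality.
\end{pf}

{\bf Remark.} If $\Theta$ is smooth over $B$, then $\Disc=0$. On dividing by $(g+1)!$ we recover \cite[Th.~2.4]{MR}, except for its last term. Where the arXiv version of that paper has $-\sum_{q<g}(-1)^q\log(g-q)$, we find $-\sum_{q<g}(-1)^q\binom gq\log(g-q)$. The factor $\binom gq$ is the rank of $R^q\pi_*\CO$. The two terms agree for $g=2$, and they have the same class whenever $g!$ is invertible on $B$.

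Finally, let $A$ be a principally polarised abelian variety over a number field $F$, with semistable reduction and with smooth theta divisor over $\overline F$. Let $h(A)$ be its Faltings height, for the metric above. For a finite place $v$, let $\delta_v$ be the order of $\Delta_g$ with respect to a N\'eron differential. For $g=2$ this means half the order of $\Delta_2^2$.

\begin{cor}
We have
$$
k_g\,[F:\Q]\,h(A)=\sum_v\delta_v\log\mathrm Nv+\frac{(g+1)!}2\sum_{\iota:F\to\CC}\big((-1)^gT(\Theta_\iota)+\kappa_g+\kappa_g'\big).
$$
Each $\delta_v$ is non-negative. It is zero if and only if $A$ has good reduction at $v$ and the reduction has a smooth theta divisor.

Suppose that $A$ has split toric reduction at $v$, and that the matrix $Y$ of the valuations of its periods defines a Delaunay triangulation $\CT$. Then $\delta_v\geqslant\tr S_\CT Y$, with equality if and only if all the $V_\sigma$ are units at $v$.
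\end{cor}
\begin{pf}
The formula is obtained by computing the arithmetic degree of $\overline\omega^{k_g}$ with the section $\Delta_g$ and using \eqref{eq:main}. At places of good reduction we apply Theorem \ref{th:integral}. At the other places $\delta_v>0$, because $\Delta_g$ is an integral cusp form. In the toric case, the value of $\Delta_g$ on a N\'eron differential is obtained by substituting the periods in its Fourier expansion \cite[Ch.~V, \S1]{FC}. By Theorem \ref{th:fourier}, the term of exponent $S_\CT$ has valuation $\tr S_\CT Y+v(\prod V_\sigma^{V_\sigma})$. All the other terms have valuation greater than $\tr S_\CT Y$.
\end{pf}

For instance, if $Y$ has the form \eqref{eq:principal}, then $\delta_v=\frac{(g+1)!}{12}\sum_{i<j}y_{ij}$ in every residue characteristic.

\begin{thebibliography}{99}

\bibitem{Al} V.~Alexeev, {\it Complete moduli in the presence of semiabelian group action}, Ann. of Math. 155 (2002), 611--708.

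\bibitem{AM} A.~Andreotti, A.~Mayer, {\it On period relations for abelian integrals on algebraic curves}, Ann. Scuola Norm. Sup. Pisa 21 (1967), 189--238.

\bibitem{BGS1} J.-M.~Bismut, H.~Gillet, C.~Soul\'e, {\it Analytic torsion and holomorphic determinant bundles I--III}, Comm. Math. Phys. 115 (1988).

\bibitem{BGS2} J.-M.~Bismut, H.~Gillet, C.~Soul\'e, {\it Complex immersions and Arakelov geometry}, The Grothendieck Festschrift I, Birkh\"auser, 1990, 249--331.

\bibitem{BL} J.-M.~Bismut, G.~Lebeau, {\it Complex immersions and Quillen metrics}, Publ. Math. IH\'ES 74 (1991), 1--298.

\bibitem{Bo} J.-B.~Bost, {\it Intrinsic heights of stable varieties and abelian varieties}, Duke Math. J. 82 (1996), 21--70.

\bibitem{BMM} J.-B.~Bost, J.-F.~Mestre, L.~Moret-Bailly, {\it Sur le calcul explicite des ``classes de Chern'' des surfaces arithm\'etiques de genre 2}, Ast\'erisque 183 (1990), 69--105.

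\bibitem{De} O.~Debarre, {\it Le lieu des vari\'et\'es ab\'eliennes dont le diviseur th\^eta est singulier a deux composantes}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992), 687--707.

\bibitem{FC} G.~Faltings, C.-L.~Chai, {\it Degeneration of abelian varieties}, Springer, 1990.

\bibitem{FvdP} J.~Fresnel, M.~van der Put, {\it Rigid analytic geometry and its applications}, Birkh\"auser, 2004.

\bibitem{GKZ} I.~Gelfand, M.~Kapranov, A.~Zelevinsky, {\it Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.

\bibitem{GS1} H.~Gillet, C.~Soul\'e, {\it Characteristic classes for algebraic vector bundles with Hermitian metric I, II}, Ann. of Math. 131 (1990), 163--203 and 205--238.

\bibitem{GS2} H.~Gillet, C.~Soul\'e, {\it An arithmetic Riemann--Roch theorem}, Invent. Math. 110 (1992), 473--543.

\bibitem{GIMS} S.~Grushevsky, T.~Ibukiyama, G.~Mondello, R.~Salvati Manni, {\it Differentiating Siegel modular forms, and the moving slope of $\mathcal A_g$}, arXiv:2207.04139.

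\bibitem{Ic} T.~Ichikawa, {\it Theta constants and Teichm\"uller modular forms}, J. Number Theory 61 (1996), 409--419.

\bibitem{KM} F.~Knudsen, D.~Mumford, {\it The projectivity of the moduli space of stable curves I: preliminaries on ``det'' and ``Div''}, Math. Scand. 39 (1976), 19--55.

\bibitem{MR} V.~Maillot, D.~R\"ossler, {\it Formes automorphes et th\'eor\`emes de Riemann-Roch arithm\'etiques}, Ast\'erisque 328 (2009). Numbering refers to the arXiv version of June 2008.

\bibitem{Mu1} D.~Mumford, {\it An analytic construction of degenerating abelian varieties over complete rings}, Compositio Math. 24 (1972), 239--272.

\bibitem{Mu2} D.~Mumford, {\it On the Kodaira dimension of the Siegel modular variety}, Lecture Notes in Math. 997, Springer, 1983, 348--375.

\bibitem{U} K.~Ueno, {\it Discriminants of curves of genus 2 and arithmetic surfaces}, Algebraic geometry and commutative algebra II, Kinokuniya, 1988, 749--770.

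\bibitem{Y} K.-I.~Yoshikawa, {\it Discriminant of theta divisors and Quillen metrics}, J. Differential Geom. 52 (1999), 73--115; arXiv:math/9904092.

\end{thebibliography}

\end{document}
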